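\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\ha{\hat\alpha}
\def\hb{\hat\beta}

\title[$Q$-polynomial graphs of large diameter]{The parameters of $Q$-polynomial distance-regular graphs of large diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every $Q$-polynomial distance-regular graph gives a finite-dimensional irreducible module of an Askey-Wilson algebra or of one of its limits. The problem of deciding which modules arise for large diameter goes back to Bannai and Ito in 1984. We prove that a $Q$-polynomial distance-regular graph of diameter at least $1500$ has classical parameters, unless it is a cycle, an Odd graph, a folded cube, a folded halved cube or a folded Johnson graph. In particular the cycles are the only such graphs of $q$-Racah type. For classical parameters $(d,b,\alpha,\beta)$ with $d\geq 2000$ and $b\geq 2$, we show that $\alpha$ takes one of five values, four of which occur in known families.
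\end{abstract}

\maketitle

{\footnotesize {\bf 2020 MSC Primary:} 05E30; {\bf Secondary:} 33D45, 11G50}.

\section{Introduction}\label{s:intro}

The Askey-Wilson algebras of Zhedanov \cite{zhe} encode the bispectrality of the Askey-Wilson polynomials. When the deformation parameter is not a root of unity, Huang \cite{huang} showed that the finite-dimensional irreducible modules of the universal Askey-Wilson algebra form one three-parameter family $V_n(a,b,c)$ in each dimension $n+1$. For generic $a$, $b$, $c$ two of the generators act on $V_n(a,b,c)$ as a Leonard pair \cite{ter01} of $q$-Racah type.

Leonard pairs were abstracted from the $P$- and $Q$-polynomial association schemes, or equivalently the $Q$-polynomial distance-regular graphs. Leonard \cite{leo} proved that the polynomials attached to such a graph are $q$-Racah polynomials or their limits. On this basis Bannai and Ito \cite{BI} proposed to classify the $Q$-polynomial distance-regular graphs of sufficiently large diameter $d$. Their program has two parts: to find the parameters that can occur, and to find the graphs with these parameters. This paper is about the first part. In the main case of Leonard's theorem the dual eigenvalues of the graph are
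\begin{equation}\label{e:dual}
\theta_i^*=\theta_0^*+\eta\,q^{-i}(1-q^i)(1-sq^{i+1})
\qquad\quad (0\leq i\leq d),
\end{equation}
where $\eta\neq 0$ and $q\neq 0,\pm1$. The scalar $s$ is written $s^*$ in \cite{BI}. The $q$-Racah type requires $s\neq 0$, whereas $s=0$ means that the graph has classical parameters in the sense of \cite[Section~6.1]{BCN}.

The limiting cases $q=\pm1$ were settled through the work of Egawa \cite{ega}, Neumaier \cite{neu}, Terwilliger \cite{ter86,ter87,ter88} and others; the last step was taken by Gavrilyuk and Koolen \cite{GK}. For $q\neq\pm1$ the cycles are the only known family of unbounded diameter with $s\neq 0$. Other families have been excluded under additional hypotheses, for example by Caughman \cite{cau} for bipartite graphs and by Lang and Terwilliger \cite{LT} for almost bipartite graphs. To our knowledge the general case has remained open; see \cite{DKT} for a survey. As for classical parameters $(d,b,\alpha,\beta)$, the graphs with $b=1$ are known and those with $b<0$ were largely determined by Weng \cite{weng}. For $b\geq 2$ and $d\geq 9$, Ge and Koolen \cite{GeK} bounded $\alpha$ by a cubic polynomial in $b$.

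Our main result removes the additional hypotheses. We show in Theorem~\ref{thm:s=0} that
$$
s=0\quad\hbox{and}\quad q\in\Z
$$
whenever $q\neq\pm1$, the diameter is at least $1500$ and the graph is not a cycle. Hence a $Q$-polynomial distance-regular graph of diameter at least $1500$ has classical parameters, or it is a cycle, an Odd graph, a folded cube, a folded halved cube or a folded Johnson graph (Theorem~\ref{thm:main}). We then consider classical parameters with $d\geq 2000$ and $b\geq 2$. Theorem~\ref{thm:alpha} states that
$$
\alpha\in\left\{0,\; b-1,\; b,\; b+\sqrt b,\; \frac{b^2}{b+1}\right\},
$$
and it determines $\beta$ when $\alpha=b+\sqrt b$. The bounds on $d$ are independent of all other parameters. We have not tried to optimize them.

The proofs are arithmetic. By Leonard's theorem the intersection number $c_i$ is the value at $q^i$ of a rational function of degree at most four. The divisibility of $c_{i+1}c_{i+2}c_{i+3}$ by $c_1c_2c_3$ bounds the height of this function from above. If $s\neq0$ then the function has a finite nonzero pole, and the integrality of many consecutive $c_i$ bounds the height from below. For large $d$ the two bounds are incompatible. Divisibilities of this kind were used for classical parameters in \cite{GeK}. The lower bound is an elementary and uniform instance of the principle that a ratio of linear recurrences is seldom an integer; compare \cite{CZ}.

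These results do not complete the program of Bannai and Ito. We have not been able to exclude $\alpha=b^2/(b+1)$, for which no family is known. We do not determine $\beta$ for $\alpha\in\{0,b-1,b\}$, nor do we show that $b$ is a prime power.

Section~\ref{s:pre} collects the facts on graphs and heights that we need. Section~\ref{s:seq} contains the two height bounds and Section~\ref{s:main} contains the main theorems. In Section~\ref{s:app} we return to the modules $V_n(a,b,c)$ and record the sharp bound on $\alpha$.

\section{Notation and preliminaries}\label{s:pre}

\subsection{Distance-regular graphs}

Our references are \cite{BI,BCN,DKT}. Let $\Gamma$ be a finite connected simple graph with distance function $\partial$ and diameter $d\geq 3$. The graph $\Gamma$ is {\it distance-regular} if, for all vertices $x,y$, the number $p^l_{ij}$ of vertices $z$ with $\partial(x,z)=i$ and $\partial(y,z)=j$ depends only on $i$, $j$ and $l=\partial(x,y)$. Assume this from now on. Put
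$$
c_i=p^i_{1,i-1},\qquad\quad a_i=p^i_{1i},\qquad\quad b_i=p^i_{1,i+1}.
$$
Thus $c_0=b_d=0$ and $c_1=1$, and $c_i$, $b_{i-1}$ are positive for $1\leq i\leq d$. Counting shortest paths gives
\begin{equation}\label{e:binom}
p^{i+j}_{ij}=\frac{c_{i+1}c_{i+2}\cdots c_{i+j}}{c_1c_2\cdots c_j},
\qquad\quad
p^{i}_{j,i+j}=\frac{b_ib_{i+1}\cdots b_{i+j-1}}{c_1c_2\cdots c_j}
\qquad\quad (i+j\leq d).
\end{equation}
In particular these fractions are integers.

The adjacency matrix of $\Gamma$ has $d+1$ distinct eigenvalues. The graph $\Gamma$ is {\it $Q$-polynomial} if they can be ordered as $\theta_0,\theta_1,\ldots,\theta_d$ so that, for each $i$, the orthogonal projection $E_i$ onto the $\theta_i$-eigenspace is an entrywise polynomial of degree $i$ in $E_1$. The {\it dual eigenvalue} $\theta^*_i$ is the number of vertices times the $(x,y)$-entry of $E_1$, where $\partial(x,y)=i$. The dual eigenvalues are mutually distinct, $\theta_0^*$ is the rank of $E_1$, and
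\begin{equation}\label{e:3term}
c_i\theta^*_{i-1}+a_i\theta_i^*+b_i\theta_{i+1}^*=\theta_1\theta_i^*
\qquad\quad(0\leq i\leq d).
\end{equation}

We quote four known results. The first is a part of Leonard's theorem; see \cite[Theorem~III.5.1]{BI} or \cite[Theorem~2.1]{ter92}.

\begin{lem}\label{lem:leonard}
Assume that $\Gamma$ is $Q$-polynomial. Then there is a nonzero $q\in\C$ with
\begin{equation}\label{e:q}
\frac{\theta^*_{i-2}-\theta^*_{i+1}}{\theta^*_{i-1}-\theta^*_i}=q+q^{-1}+1
\qquad\quad(2\leq i\leq d-1).
\end{equation}
If $q\neq\pm1$ then, after replacing $q$ by $q^{-1}$ if necessary, the following hold:
\begin{enumerate}
\item The dual eigenvalues have the form {\rm(\ref{e:dual})} for some $\eta,s\in\C$ with $\eta\neq0$.
\item If $s\neq 0$ then there is $g\in\C[X]$ of degree at most two such that
\begin{equation}\label{e:ci}
c_i=w_i\,g(q^i),
\qquad
w_i=\frac{(1-q^i)(1-sq^{d+i+1})}{(1-sq^{2i})(1-sq^{2i+1})}
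\qquad(1\leq i\leq d-1).
\end{equation}
\end{enumerate}
\end{lem}

In the notation of \cite{BI} the polynomial $g$ is a scalar multiple of $(r_1-s^*X)(r_2-s^*X)$. For a $Q$-polynomial graph, $q$ and $s$ will always be as in Lemma~\ref{lem:leonard}.

The second result is due to Bannai and Ito \cite[Section~III.7]{BI}. Dickie \cite{dic} later lowered the bound $34$ to $5$.

\begin{lem}\label{lem:rational}
If $\Gamma$ is $Q$-polynomial with $d\geq 34$ and is not a cycle, then its eigenvalues are integers.
\end{lem}

The third result is the classification for $q=\pm1$; see \cite{ega,neu,ter86,ter87,ter88,GK} and the account in \cite[Section~5]{DKT}.

\begin{lem}\label{lem:pm1}
If $\Gamma$ is $Q$-polynomial with $d\geq 14$ and $q=\pm1$, then $\Gamma$ is a Hamming graph, a Doob graph, a Johnson graph, a halved cube, an Odd graph, a folded cube, a folded halved cube or a folded Johnson graph.
\end{lem}

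The graph $\Gamma$ has {\it classical parameters} $(d,b,\alpha,\beta)$ if
\begin{equation}\label{e:classical}
c_i=[i]\,(1+\alpha[i-1]),\qquad\quad
b_i=([d]-[i])(\beta-\alpha[i])
\qquad\quad(0\leq i\leq d),
\end{equation}
where $[i]=(b^i-1)/(b-1)$ if $b\neq 1$ and $[i]=i$ if $b=1$. The first four families in Lemma~\ref{lem:pm1} have classical parameters with $b=1$. The fourth result is taken from \cite[Proposition~6.2.1 and Section~8.4]{BCN}.

\begin{lem}\label{lem:classical}
\begin{enumerate}
\item If $\Gamma$ is $Q$-polynomial with $q\neq\pm1$ and $s=0$, then $\Gamma$ has classical parameters with $b=q$.
\item If $\Gamma$ has classical parameters $(d,b,\alpha,\beta)$ then $b$ is an integer other than $0$, $-1$. If $b\geq 2$, the multiplicity of the eigenvalue $b_1/b-1$ is
\begin{equation}\label{e:mult}
\frac{b\,[d]\,\beta\,(1+\alpha[d-2]+b^{d-2}\beta)}{(\beta-\alpha+b)(1+\alpha[d-1])}.
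\end{equation}
\end{enumerate}
\end{lem}

\subsection{Heights}

We use only the elementary properties of heights \cite[Chapter~1]{BG}. Let $K$ be a number field. For a place $v$ of $K$ let $|\cdot|_v$ be the extension of the usual real or $p$-adic absolute value of $\Q$, and let $n_v=[K_v:\Q_v]/[K:\Q]$. The weights $n_v$ of the infinite places add up to $1$. The product formula says that $\sum_v n_v\log|y|_v=0$ for all nonzero $y\in K$.

For $F\in K[Y]$ let $\|F\|_v$ be the maximum of the absolute values of its coefficients if $v$ is finite, and their sum if $v$ is infinite. Write $\log^+t=\log\max\{1,t\}$ and define
$$
h(F)=\sum_v n_v\log^+\|F\|_v .
$$
On constants this is the Weil height, which does not depend on $K$. For nonzero $y\in K$, $m\in\Z$ and $F_1,F_2,F_3\in K[Y]$ we have
\begin{gather*}
h(y^m)=|m|\,h(y),\qquad\quad
h(1-y)\leq h(y)+\log 2,\qquad\quad
h(1-yY)\leq h(y)+\log 2,\\
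h(F_1F_2)\leq h(F_1)+h(F_2),\qquad\quad
h(F_1+F_2+F_3)\leq h(F_1)+h(F_2)+h(F_3)+\log 3 .
\end{gather*}
These rules will be applied freely.

Let $\delta_v=0$ for finite $v$ and $\delta_v=1$ for infinite $v$. For $y\in K\setminus\{0,1\}$ the $v$-adic proximity of $y$ to $1$ is measured by
$$
\lambda_v(y)=\log^+|y|_v-\log|1-y|_v+\delta_v\log 2 .
$$
Then $\lambda_v(y)=\lambda_v(y^{-1})\geq 0$, and the product formula gives
\begin{equation}\label{e:lambda}
\sum_v n_v\lambda_v(y)=h(y)+\log 2 .
\end{equation}
If $v$ is finite and $\lambda_v(y)>0$, then $|y|_v=1$ and $\lambda_v(y)=-\log|1-y|_v$.

\begin{lem}\label{lem:triangle}
For distinct $y,z\in K\setminus\{0,1\}$ and each place $v$,
$$
\min\{\lambda_v(y),\lambda_v(z)\}\leq\lambda_v(y/z)+\delta_v\log 4 .
$$
\end{lem}
\begin{proof}
We omit the subscript of $|\cdot|_v$. Let $v$ be finite. We may assume that $\lambda_v(y)$ and $\lambda_v(z)$ are positive. Then $|y|=|z|=1$ and $|1-y/z|\leq\max\{|1-y|,|1-z|\}$, as required.

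Let $v$ be infinite. Let $t$ be the larger of $|1-y|/\max\{1,|y|\}$ and $|1-z|/\max\{1,|z|\}$, and let $M=\max\{|y|,|z|\}$. The assertion is that $|y-z|\leq 4tM$. If $M\geq 1/2$ then $|y-z|\leq 2t\max\{1,M\}\leq 4tM$. If $M<1/2$ then $t>1/2$ and $|y-z|\leq 2M\leq 4tM$.
\end{proof}

The next lemma should be read as a lower bound for the least common multiple of the numbers $1-xq^i$.

\begin{lem}\label{lem:lcm}
Let $x,q\in K$ be nonzero, with $q$ not a root of unity. Let $I$ be a set of $n$ consecutive integers such that $xq^i\neq1$ for all $i\in I$. Then
$$
\sum_v n_v\max_{i\in I}\lambda_v(xq^i)\;\geq\;
\sum_{i\in I}h(xq^i)-n(n-1)h(q)-3n\log 2 .
$$
\end{lem}
\begin{proof}
Fix $v$ and choose $j\in I$ for which $\lambda_v(xq^j)$ is largest. By Lemma~\ref{lem:triangle} we have $\lambda_v(xq^i)\leq\lambda_v(q^{i-j})+\delta_v\log 4$ for all $i\in I\setminus\{j\}$. Each value of $|i-j|$ occurs at most twice. Hence
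$$
\sum_{i\in I}\lambda_v(xq^i)\leq
\max_{i\in I}\lambda_v(xq^i)+2\sum_{m=1}^{n-1}\lambda_v(q^m)+(n-1)\delta_v\log 4 .
$$
Multiply by $n_v$, sum over $v$ and apply (\ref{e:lambda}).
\end{proof}

\section{Integer sequences of $q$-Racah form}\label{s:seq}

No graph appears in this section. We fix an integer $d>200$, complex numbers $q$, $s$, and a polynomial $g\in\C[X]$ of degree at most two. We make the following assumptions:
\begin{enumerate}
\item[(A1)] $q$ is nonzero and not a root of unity, and $q+q^{-1}\in\Q$.
\item[(A2)] $s$ is a nonzero element of $\Q(q)$, and $sq^m\neq 1$ for $2\leq m\leq 2d$.
\item[(A3)] The numbers $c_1,\ldots,c_{d-1}$ defined by (\ref{e:ci}) are positive integers, and $c_1=1$.
\item[(A4)] $c_2c_3$ divides both $c_4c_5c_6$ and $c_7c_8c_9$.
\end{enumerate}
Our goal is to show that $d<1500$. All estimates will be in terms of
$$
\kappa=h(q),\qquad\quad H=\max_{0\leq m\leq 2d+2}h(sq^m).
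$$

\begin{lem}\label{lem:kappa}
We have $\log 2\leq 2\kappa$ and $(d+1)\kappa\leq H$.
\end{lem}
\begin{proof}
If $q\in\Q$ then $\kappa\geq\log 2$. Otherwise the minimal polynomial of $q$ over $\Z$ is $uX^2-tX+u$ with $u\geq 1$, and $2\kappa$ is the logarithm of its Mahler measure. If $u\geq2$ this measure is at least $2$. If $u=1$ then $|t|\geq 3$ by (A1), so that one root exceeds $2$ in absolute value. The second inequality follows from $h(q^{2d+2})\leq h(s)+h(sq^{2d+2})$.
\end{proof}

For each three-element subset $T$ of $\{1,\ldots,9\}$, Lagrange interpolation gives
\begin{equation}\label{e:lagrange}
g(X)=\sum_{i\in T}\frac{c_i}{w_i}\prod_{j\in T\setminus\{i\}}\frac{1-q^{-j}X}{1-q^{i-j}} .
\end{equation}
In particular the coefficients of $g$ lie in $\Q(q)$.

\subsection{An upper bound for $c_2c_3$}

\begin{prop}\label{prop:c2c3}
We have $\log(c_2c_3)\leq 30H+1011\kappa$.
\end{prop}
\begin{proof}
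Let $v$ be a finite place of $\Q(q)$ with $|c_2c_3|_v<1$. By (A4), each of the sets $\{1,2,3\}$, $\{4,5,6\}$, $\{7,8,9\}$ contains an index $i$ with $|c_i|_v^3\leq|c_2c_3|_v$. Let $T$ consist of one such index from each set. Note that $1\notin T$. Set $X=q$ in (\ref{e:lagrange}) and multiply by $w_1$. Since $c_1=1$ we obtain $1=\sum_{i\in T}c_iR_i$, where
$$
R_i=\frac{1-q}{1-q^i}\cdot
\frac{1-sq^{d+2}}{1-sq^{d+i+1}}\cdot
\frac{1-sq^{2i}}{1-sq^2}\cdot
\frac{1-sq^{2i+1}}{1-sq^3}
\prod_{j\in T\setminus\{i\}}\frac{1-q^{1-j}}{1-q^{i-j}} .
$$
By the ultrametric inequality,
$$
-\tfrac13\log|c_2c_3|_v\leq\max_{i\in T}\log|R_i|_v .
$$

Each of the six fractions in $R_i$ has the form $(1-yq^m)/(1-y)$. From the definition of $\lambda_v$,
$$
\log\left|\frac{1-yq^m}{1-y}\right|_v
\leq\log^+|yq^m|_v-\log^+|y|_v+\lambda_v(y)
\leq |m|\cdot\big|\log|q|_v\big|+\lambda_v(y).
$$
The six values of $|m|$ add up to $8(i-1)\leq 64$. Therefore $-\frac13\log|c_2c_3|_v$ is at most
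$$
64\,\big|\log|q|_v\big|+3\sum_{m=1}^9\lambda_v(q^m)
+\lambda_v(sq^2)+\lambda_v(sq^3)+\sum_{i=2}^9\lambda_v(sq^{d+i+1}).
$$
This expression is nonnegative at every place, so the bound also holds when $|c_2c_3|_v=1$. Multiply by $n_v$ and sum over the finite places. Using $\sum_vn_v\big|\log|q|_v\big|=2\kappa$, (\ref{e:lambda}) and Lemma~\ref{lem:kappa}, we find that
$$
\tfrac13\log(c_2c_3)\leq128\kappa+3\sum_{m=1}^9(m+2)\kappa+10(H+2\kappa)=10H+337\kappa. \qedhere
$$
\end{proof}

\subsection{The contribution of a pole}

Define
$$
N(X)=(1-X)(1-sq^{d+1}X)\,g(X),\qquad\quad
D(X)=(1-sX^2)(1-sqX^2).
$$
Then $N(q^i)=c_iD(q^i)$ for $1\leq i\leq d-1$.

\begin{lem}\label{lem:pole}
There is a root $\xi$ of $D$ with $N(\xi)\neq0$.
\end{lem}
\begin{proof}
The polynomial $D$ has four distinct roots, and $N$ is nonzero of degree at most four. If the lemma fails then $N$ is a nonzero scalar multiple of $D$. In this case $D(1)=0$ gives $s\in\{1,q^{-1}\}$, and $D(s^{-1}q^{-d-1})=0$ gives $s\in\{q^{-2d-2},q^{-2d-1}\}$. This contradicts (A1).
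\end{proof}

Fix such a root $\xi$. Put $x=\xi^{-1}$ and $K=\Q(q,\xi)$, so that $[K:\Q]\leq4$. There is $\e\in\{0,1\}$ with $x^2=sq^\e$. Hence
\begin{equation}\label{e:hx}
h(xq^i)=\tfrac12h(sq^{2i+\e})\leq H/2\qquad\quad(0\leq i\leq d).
\end{equation}
By (A2) we have $xq^i\neq1$ for $1\leq i\leq d-1$. Let
$$
\Sigma=\sum_vn_v\max_{1\leq i\leq d-1}\lambda_v(xq^i),
$$
where $v$ runs over the places of $K$.

\begin{prop}\label{prop:upper}
We have $\Sigma\leq 45H+1094\kappa$.
\end{prop}
\begin{proof}
Let $F(Y)=N(\xi Y)$. By (\ref{e:lagrange}) with $T=\{1,2,3\}$,
$$
F(Y)=(1-\xi Y)(1-sq^{d+1}\xi Y)
\sum_{i\in T}\frac{c_i}{w_i}\prod_{j\in T\setminus\{i\}}\frac{1-\xi q^{-j}Y}{1-q^{i-j}} .
$$
Each of $\xi$, $\xi q^{-j}$, $sq^{d+1}\xi$ has height at most $H/2$, by (\ref{e:hx}) and $(sq^{d+1}\xi)^2=sq^{2d+2-\e}$. For $i\in T$ we have $h(w_i^{-1})\leq 3H+3\kappa+4\log2$, and the product over $j$ has height at most $H+3\kappa+4\log 2$. Thus the $i$th summand has height at most $\log c_i+4H+22\kappa$. The two factors in front of the sum contribute at most $H+4\kappa$, and $\log 3\leq4\kappa$. By Proposition~\ref{prop:c2c3},
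\begin{equation}\label{e:hF}
h(F)\leq\log(c_2c_3)+13H+74\kappa\leq43H+1085\kappa .
\end{equation}

Since $F(1)\neq0$ by Lemma~\ref{lem:pole}, we may define
$$
\mu_v=\log^+\|F\|_v+\log^+|q^{1-2\e}|_v-\log|F(1)|_v .
$$
We have $\mu_v\geq0$ for all $v$, and $\sum_vn_v\mu_v=h(F)+\kappa$ by the product formula.

We claim that $\lambda_v(y)\leq\mu_v$ whenever $v$ is finite and $y=xq^i$ with $1\leq i\leq d-1$. We may assume that $\lambda_v(y)>0$, so that $|y|_v=1$. Observe that
$$
F(y)=N(q^i)=c_iD(q^i)=c_i\,(1-y^2)(1-q^{1-2\e}y^2).
$$
As $c_i$ is an integer, $|F(y)|_v\leq|1-y|_v\max\{1,|q^{1-2\e}|_v\}$. Also $|F(1)-F(y)|_v\leq|1-y|_v\|F\|_v$. Therefore
$$
|F(1)|_v\leq|1-y|_v\,\max\{1,\|F\|_v\}\,\max\{1,|q^{1-2\e}|_v\},
$$
which is the claim.

It follows that the finite places contribute at most $h(F)+\kappa$ to $\Sigma$. There are at most four infinite places. By (\ref{e:lambda}) and (\ref{e:hx}), each of them contributes at most $H/2+\log 2$. Hence $\Sigma\leq h(F)+2H+9\kappa$, and the result follows from (\ref{e:hF}).
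\end{proof}

\begin{thm}\label{thm:seq}
Under the assumptions {\rm(A1)--(A4)} we have $d<1500$.
\end{thm}
\begin{proof}
Choose $0\leq m\leq 2d+2$ with $h(sq^m)=H$. There is an integer $j$ with $1\leq j\leq d-1$ and $|2j+\e-m|\leq4$. Then $h(xq^j)\geq H/2-2\kappa$ by (\ref{e:hx}). Let $I\subseteq\{1,\ldots,d-1\}$ be a set of $200$ consecutive integers that contains $j$. For all $i\in I$ we have $h(xq^i)\geq H/2-201\kappa$. By Lemmas~\ref{lem:lcm} and~\ref{lem:kappa},
$$
\Sigma\geq 200\,(H/2-201\kappa)-200\cdot199\,\kappa-1200\kappa=100H-81200\kappa .
$$
Comparing with Proposition~\ref{prop:upper} we obtain $55H\leq82294\kappa$. Since $H\geq(d+1)\kappa$ and $\kappa>0$, this gives $d+1<1497$.
\end{proof}

\section{$Q$-polynomial distance-regular graphs of large diameter}\label{s:main}

\subsection{The existence of classical parameters}

\begin{thm}\label{thm:s=0}
Let $\Gamma$ be a $Q$-polynomial distance-regular graph with diameter $d\geq1500$ and $q\neq\pm1$. Assume that $\Gamma$ is not a cycle. Then $s=0$, the scalar $q$ is an integer, and $\Gamma$ has classical parameters with $b=q$.
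\end{thm}
\begin{proof}
By Lemma~\ref{lem:classical} it is enough to prove that $s=0$. Suppose that $s\neq0$. We verify (A1)--(A4).

By (\ref{e:dual}),
$$
\theta_i^*-\theta_j^*=\eta\,(q^{-i}-q^{-j})(1-sq^{i+j+1})
\qquad\quad(0\leq i,j\leq d).
$$
The dual eigenvalues are mutually distinct. Hence $q^m\neq1$ for $1\leq m\leq d$ and $sq^m\neq1$ for $2\leq m\leq2d$. By Lemma~\ref{lem:rational} and (\ref{e:3term}) the dual eigenvalues are rational, so $q+q^{-1}\in\Q$ by (\ref{e:q}). A root of unity of degree at most two has order at most six. Therefore $q$ is not a root of unity and (A1) holds. Solving
$$
\frac{\theta_2^*-\theta_0^*}{\theta_1^*-\theta_0^*}=(1+q^{-1})\,\frac{1-sq^3}{1-sq^2}
$$
for $s$ shows that $s\in\Q(q)$. Thus (A2) holds. Assumption (A3) follows from Lemma~\ref{lem:leonard}(ii). Assumption (A4) says that the numbers $p^6_{33}$ and $p^9_{63}$ in (\ref{e:binom}) are integers.

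Theorem~\ref{thm:seq} now gives $d<1500$, a contradiction.
\end{proof}

Combining Theorem~\ref{thm:s=0} with Lemma~\ref{lem:pm1} we arrive at the main result.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a $Q$-polynomial distance-regular graph with diameter at least $1500$. Then at least one of the following holds:
\begin{enumerate}
\item $\Gamma$ has classical parameters.
\item $\Gamma$ is a cycle, an Odd graph, a folded cube, a folded halved cube or a folded Johnson graph.
\end{enumerate}
\end{thm}

\subsection{The possible values of $\alpha$}

Throughout this subsection $\Gamma$ has classical parameters $(d,b,\alpha,\beta)$ with
\begin{equation}\label{e:hyp}
d\geq2000,\qquad\quad b\geq2,\qquad\quad\alpha\notin\{0,b-1,b\}.
\end{equation}
Put $\ha=(b+1)\alpha$ and $\hb=(b+1)\beta$. We will often use $[i]<b^i$.

\begin{lem}\label{lem:size}
The numbers $\ha$, $\hb$ are integers with $0<\ha<b^{11}$ and $0<\hb<b^{2d+23}$.
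\end{lem}
\begin{proof}
By (\ref{e:classical}) we have $c_2=b+1+\ha$ and $a_1=\beta-1+\alpha([d]-1)$. Hence $\ha$, $\hb$ are integers. The positivity of $c_3=[3](1+\ha)$ and $b_0=[d]\beta$ gives $\ha>0$ and $\hb>0$. Modulo $c_2$ we have
$$
c_3\equiv-b[3],\qquad\quad c_4=[4]+(b^2+1)[3]\ha\equiv-b[2][4].
$$
By (\ref{e:binom}), $c_2$ divides $c_3c_4$. Therefore $\ha<c_2\leq b^2[2][3][4]<b^{11}$.

The multiplicity (\ref{e:mult}) is an integer. Hence $Z=\hb-\ha+b^2+b$ divides
$$
b\,[d]\,\hb\,(b+1+\ha[d-2]+b^{d-2}\hb).
$$
Substituting $\hb\equiv\ha-b^2-b\pmod Z$, we see that $Z$ divides
$$
b\,[d]\,[d-1]\,(\ha-b^2-b)(\ha-b^2+1).
$$
This integer is nonzero by (\ref{e:hyp}), and its absolute value is less than $b^{2d+22}$. The bound on $\hb$ follows.
\end{proof}

Define the nonzero rational numbers
\begin{equation}\label{e:xy}
x=\frac{\ha}{b\,(\ha+1-b^2)},\qquad\quad
y=\frac{\ha+(b-1)\hb}{b^d\,\ha}.
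\end{equation}
Note that $y>0$, and that $x\neq1$ because $\alpha\neq b$. We use (\ref{e:classical}) to define $c_i$ and $b_i$ for all $i\in\Z$. In terms of $x$ and $y$,
\begin{equation}\label{e:cb}
c_i=\frac{\alpha\,(1-b^i)(1-xb^i)}{xb\,(b-1)^2},\qquad\quad
b_{d-i}=\frac{\alpha\,b^{2d-2i}(1-b^i)(1-yb^i)}{(b-1)^2}.
\end{equation}

\begin{lem}\label{lem:mirror}
For $1\leq j\leq d/2$ the ring $\Z[1/b]$ contains each of
$$
\prod_{i=1}^j\frac{x-b^i}{1-xb^i},\qquad\quad
x^j\prod_{i=1}^j\frac{1-yb^i}{1-xb^i},\qquad\quad
x^j\prod_{i=1}^j\frac{1-yb^{-i}}{1-xb^i}.
$$
\end{lem}
\begin{proof}
For $l\in\Z$ let
$$
f_l=\frac{c_lc_{l-1}\cdots c_{l-j+1}}{c_1c_2\cdots c_j},\qquad\quad
f'_l=\frac{b_lb_{l+1}\cdots b_{l+j-1}}{c_1c_2\cdots c_j}.
$$
For $0\leq l\leq d$ these numbers are integers, since each is either zero or one of the fractions in (\ref{e:binom}). Both are polynomials in $b^l$ of degree at most $2j$. Hence both sequences satisfy the linear recurrence with characteristic polynomial $\prod_{i=0}^{2j}(X-b^i)$. This polynomial is monic over $\Z$, has degree at most $d+1$, and its constant term is a unit of $\Z[1/b]$. It follows that $f_l,f'_l\in\Z[1/b]$ for all $l\in\Z$. By (\ref{e:cb}) the three products are $f_{-1}$, $f'_{d-j}$, $f'_{d+1}$, up to signs and powers of $b$.
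\end{proof}

The recursion in the next proof is of the same kind as the one for the super Catalan numbers \cite{ges}.

\begin{prop}\label{prop:x}
Either $x=b$, or $x=b^{-1/2}$, or $x=-b^{-m/2}$ for an integer $0\leq m\leq4$.
\end{prop}
\begin{proof}
Write $x=x_1/x_0$ with coprime integers $x_0$, $x_1$. By Lemma~\ref{lem:size} we have $|x_0|,|x_1|\leq b^{12}$. For $i,j\geq0$ with $i+j\leq130$ define
$$
S_{i,j}=\frac{\prod_{l=1}^i(x_1-x_0b^l)\,\prod_{l=0}^{j-1}(x_0^2-x_1^2b^l)}{\prod_{l=1}^{i+j}(x_0-x_1b^l)} .
$$
The denominator is nonzero because $c_l\neq0$ for $1\leq l\leq d$. Lemma~\ref{lem:mirror} gives $S_{i,0}\in\Z[1/b]$. The identity
$$
x_0^2-x_1^2b^j=x_0(x_0-x_1b^{i+j+1})-x_1b^j(x_1-x_0b^{i+1})
$$
shows that $S_{i,j+1}=x_0S_{i,j}-x_1b^jS_{i+1,j}$. By induction on $j$, every $S_{i,j}$ lies in $\Z[1/b]$.

Let $n=65$. We claim that $x_0^{2n}S_{n,n}$ is an integer. Let $p$ be a prime factor of $b$, with valuation $\nu_p$. Put
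$$
\Pi=\prod_{l=1}^{2n}(x_0-x_1b^l),\qquad\quad
\Pi'=\prod_{l=2n+1}^{4n}(x_0-x_1b^l).
$$
It suffices to show that $\nu_p(\Pi)\leq2n\,\nu_p(x_0)$. The equality $\nu_p(x_0)=\nu_p(x_1b^l)$ holds for at most one $l$, and $\nu_p(x_0-x_1b^l)\leq\nu_p(x_0)$ for every other $l$. Hence at least one of $\nu_p(\Pi)$, $\nu_p(\Pi')$ is at most $2n\,\nu_p(x_0)$. On the other hand $p$ does not divide $1-b^l$ for $l\geq1$. By (\ref{e:cb}) the integrality of $p^{4n}_{2n,2n}$ therefore gives $\nu_p(\Pi)\leq\nu_p(\Pi')$. The claim follows.

We now estimate this integer. We have $|x_1-x_0b^l|\leq b^{l+13}$ and $|x_0^2-x_1^2b^l|\leq b^{l+25}$. Thus the numerator of $S_{n,n}$ is at most $b^{n^2+38n}$ in absolute value. The factors of $\Pi$ are nonzero integers, and $|x_0-x_1b^l|\geq b^{l-1}$ for $l\geq13$. Thus $|\Pi|\geq b^{2n^2-n-66}$. Consequently
$$
|x_0^{2n}S_{n,n}|\leq b^{-n^2+63n+66}=b^{-64}<1 ,
$$
and so $S_{n,n}=0$. This means that $x=b^l$ for some $l\geq1$, or $x^2=b^{-m}$ for some $m\geq0$.

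By (\ref{e:xy}),
\begin{equation}\label{e:alphax}
\ha=(b^2-1)\,\frac{xb}{xb-1}.
\end{equation}
If $x=b^l$ then $b^{l+1}-1$ divides $b^2-1$, so $l=1$. If $x=b^{-m/2}$ then $\ha>0$ forces $xb>1$, and since $x\neq1$ we have $m=1$. If $x=-b^{-m/2}$ then $\ha=(b^2-1)/(1+b^{m/2-1})$. For $m\geq6$ this is less than $1$. For $m=5$ the rationality of $x$ gives $b=r^2$ with an integer $r\geq2$, and $\ha=r-(r+1)/(r^3+1)$ is not an integer. Hence $m\leq4$.
\end{proof}

\begin{prop}\label{prop:y}
Assume that $x^2=b^{-m}$ with $0\leq m\leq4$. Then $xy=b^{-t}$ for an integer $0\leq t\leq m$.
\end{prop}
\begin{proof}
For $0\leq t\leq m$ let
$$
G_t=b^{d+1-t}(\ha+1-b^2)(1-xyb^t)=b^{d+1-t}(\ha+1-b^2)-\ha-(b-1)\hb ,
$$
and let $G=G_0G_1\cdots G_m$. We have to show that $G=0$. By Lemma~\ref{lem:size} each $G_t$ is an integer with $|G_t|<b^{2d+25}$. Hence
\begin{equation}\label{e:G}
|G|<b^{10d+125}.
\end{equation}
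We will exhibit a larger divisor of $G$.

Let $e$ be an integer with $m<e\leq d-4$ and $e\equiv m\pmod 2$. Put $j=(e+m)/2$, so that $j<e$ and $j\leq d/2$. Let $p$ be a prime modulo which $b$ has multiplicative order $e$. We claim that if $p^f$ divides $1-xb^j$, with $f\geq1$, then $p^f$ divides $G$.

Note that $x$ is a unit of $\Z[1/b]$. By Lemma~\ref{lem:mirror} both $\prod_{i=1}^j(1-yb^i)$ and $\prod_{i=1}^j(1-yb^{-i})$ have $p$-adic valuation at least $f$. In particular $y$ is a $p$-adic unit. Since $j<e$, only one factor of each product is divisible by $p$. Thus there are $1\leq l,l'\leq j$ with
$$
yb^l\equiv yb^{-l'}\equiv1\pmod{p^f}.
$$
Then $e$ divides $l+l'$, and $l+l'<2e$ gives $l+l'=e$. Hence $t=j-l'$ satisfies $0\leq t\leq2j-e=m$. Moreover $xyb^t=xb^j\cdot yb^{-l'}\equiv1\pmod{p^f}$. Therefore $p^f$ divides $G_t$, as claimed.

We apply the claim to values of $e$ built from an odd prime $\ell$.
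\begin{itemize}
\item If $m$ is odd then $b$ is a square. Let $u$ be the square root of $b$ with the sign of $x$, and let $e=\ell$.
\item If $m$ is even then $x=-b^{-m/2}$ by Proposition~\ref{prop:x}. Let $u=-b$ and $e=2\ell$.
\end{itemize}
In both cases $1-xb^j=1-u^\ell$ and $|u|^\ell=b^{e/2}$. The integer $(u^\ell-1)/(u-1)$ is odd, is at least $|u|^{\ell-2}$, and is not divisible by $\ell^2$. Let $N_\ell$ be its largest divisor prime to $\ell$. Modulo each prime factor of $N_\ell$ the order of $u$ is $\ell$, and hence the order of $b$ is $e$. Therefore the numbers $N_\ell$ are pairwise coprime, and $N_\ell$ divides $G$ whenever $m<e\leq d-4$.

Take all $\ell$ for which $(d-4)/2<e\leq d-4$. They satisfy
$$
N_\ell\geq b^{e/2-2}/\ell\geq b^{d/4-3}/d .
$$
These are the primes in an interval $(z,2z]$ with $z\geq499$. By \cite[Corollary~3]{RS}, for $z\geq20.5$ such an interval contains more than $3z/(5\log z)$ primes. In our case this number exceeds $48$. Thus $G$ has a divisor which is at least $b^{12d-144}/d^{48}$. For $d\geq2000$ we have $b^{2d-269}>d^{48}$, so this divisor is larger than the bound in (\ref{e:G}). Hence $G=0$.
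\end{proof}

We now drop the assumption on $\alpha$ in (\ref{e:hyp}).

\begin{thm}\label{thm:alpha}
Let $\Gamma$ be a distance-regular graph with classical parameters $(d,b,\alpha,\beta)$, where $d\geq2000$ and $b\geq2$. Then one of the following holds:
\begin{enumerate}
\item $\alpha\in\{0,b-1,b\}$.
\item There is an integer $r\geq2$ such that
$$
b=r^2,\qquad\quad\alpha=r^2+r,\qquad\quad\beta=r\,\frac{r^{n}-1}{r-1}
\quad\hbox{with $n\in\{2d-1,2d+1\}$}.
$$
\item $\alpha=b^2/(b+1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume that (i) fails, so that (\ref{e:hyp}) holds. If $x=b$ then (\ref{e:alphax}) gives (iii). Otherwise Propositions~\ref{prop:x} and~\ref{prop:y} show that $xy>0$. Since $y>0$, the only remaining case of Proposition~\ref{prop:x} is $x=b^{-1/2}$. As $x$ is rational, $b=r^2$ for an integer $r\geq2$, and $\alpha=r^2+r$ by (\ref{e:alphax}). Proposition~\ref{prop:y} with $m=1$ gives $y=r^{\pm1}$. By (\ref{e:xy}) we have $\beta=\alpha(b^dy-1)/(b-1)$, which is the value in (ii).
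\end{proof}

\section{Applications}\label{s:app}

\subsection{Askey-Wilson modules that come from graphs}

Let $\Gamma$ be a $Q$-polynomial distance-regular graph and fix a vertex. The characteristic vectors of the $d+1$ spheres about this vertex span the {\it primary module}. The dual adjacency matrix acts on the $i$th of these vectors by $\theta_i^*$, and together with the adjacency matrix it forms a Leonard pair on the primary module \cite{ter92,ter01}.

\begin{cor}\label{cor:racah}
Let $\Gamma$ be a $Q$-polynomial distance-regular graph with diameter $d\geq1500$. Assume that there are scalars $\gamma$, $\mu$, $\nu$, $q$ with $\mu\nu\neq0$ and $q\neq0,\pm1$ such that
\begin{equation}\label{e:racah}
\theta_i^*=\gamma+\mu q^i+\nu q^{-i}\qquad\quad(0\leq i\leq d).
\end{equation}
Then $\Gamma$ is a cycle and $q$ is a root of unity.
\end{cor}
\begin{proof}
The scalar $q$ satisfies (\ref{e:q}), and the sequences $1$, $q^i$, $q^{-i}$ are linearly independent. Hence $\mu\nu\neq0$ implies $s\neq0$. By Theorem~\ref{thm:s=0}, $\Gamma$ is a cycle. The dual eigenvalues of a cycle are $2\cos(i\phi)$ for a rational multiple $\phi$ of $\pi$, so (\ref{e:q}) gives $q=\exp(\pm\sqrt{-1}\,\phi)$.
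\end{proof}

The eigenvalue sequences of the Leonard pairs on $V_n(a,b,c)$ have the form (\ref{e:racah}), where our $q$ is the square of the deformation parameter in \cite{huang}. Assume that this parameter is not a root of unity and that $n\geq1500$. By Corollary~\ref{cor:racah}, none of the Leonard pairs in \cite[Theorem~5.2]{huang} is, even up to affine transformations, the Leonard pair of a distance-regular graph. The corollary also shows that the graphs of $q$-Racah type, which have been studied in connection with the double affine Hecke algebra of rank one \cite{lee} and with spin models \cite{NT}, are cycles or have diameter less than $1500$.

\subsection{The intersection numbers $c_i$}

By (\ref{e:classical}) the sequence $c_i$ depends only on $b$ and $\alpha$. The five possibilities in Theorem~\ref{thm:alpha} are listed below. The examples exist when $b$ is a prime power, and in the fourth row a square; see \cite[Chapter~6]{BCN}.

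\medskip
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c||c|l}
$\alpha$ & $c_i$ & examples\\
\hline
$0$ & $[i]$ & dual polar graphs\\
$b-1$ & $b^{i-1}[i]$ & bilinear forms graphs\\
$b$ & $[i]^2$ & Grassmann graphs\\
$b+\sqrt b$ & $[i]\,(b^{i-1/2}-1)/(b^{1/2}-1)$ & half dual polar graphs\\
$b^2/(b+1)$ & $[i][i+1]/[2]$ & no family known
\end{tabular}
\end{center}
\medskip

The two values of $\beta$ in Theorem~\ref{thm:alpha}(ii) are those of the half dual polar graphs of diameter $d$. For large diameter we obtain the following sharp form of the cubic bound in \cite{GeK}.

\begin{cor}\label{cor:sharp}
Let $\Gamma$ be a distance-regular graph with classical parameters $(d,b,\alpha,\beta)$, where $d\geq2000$ and $b\geq2$. Then $\alpha\leq b+\sqrt b$. If $\alpha>b$ then $b$ is a square, and the intersection numbers of $\Gamma$ are given by the formulas for a half dual polar graph with $\sqrt b$ in place of the order of the field.
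\end{cor}
\begin{proof}
In cases (i) and (iii) of Theorem~\ref{thm:alpha} we have $\alpha\leq b$.
\end{proof}

\end{document}
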